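\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\norm}[1]{\|#1\|}
\newcommand{\tnorm}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\brak}[1]{\langle #1\rangle}
\newcommand{\xx}{\brak{\xi}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\dm}{\,{\rm d}\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\sG}{\mathsf G}
\newcommand{\sE}{\mathsf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fq}{\mathfrak q}
\newcommand{\bL}{\mathbf L}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
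\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Singularities for the Landau--Fermi--Dirac equation]{Finite-time singularities for the inhomogeneous Landau--Fermi--Dirac equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Pauli exclusion principle does not prevent singularity formation in the spatially inhomogeneous Landau--Fermi--Dirac equation. On $\T^d$, $d\ge3$, with collision kernel $|z|^{\gamma+2}\Pi(z)$, $\gamma\ge-3$, we construct Schwartz initial data whose mass and energy densities blow up in finite time whenever $d+\gamma>2\sqrt d/(\sqrt d-1)$. In dimension three the condition reads $\gamma>\sqrt3$, and the result proves a conjecture of Golding and Henderson. In every dimension $d\ge7$ it covers the Coulomb kernel $\Pi(z)/|z|$, for which they proved global regularity in dimension three.

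The same statements hold for the classical Landau equation. The main new ingredient is a way of lifting implosions of the compressible Euler equations that applies even when fast particles are essentially collisionless, as they are for soft potentials. The proof is self-contained and uses no computer assistance.
\end{abstract}

\maketitle

\section{Introduction}

The Landau--Fermi--Dirac (LFD) equation describes a gas of fermions undergoing grazing collisions. Because of the Pauli exclusion principle, its solutions satisfy $0\le f\le1$ in suitable units. This bound leaves room for \emph{tail fattening}: the distribution may spread to larger and larger velocities near one point, so that the mass and energy densities
\[
\rho(t,x)\coloneqq\int_{\R^d}f\dd v\qquad\text{and}\qquad \mathcal E(t,x)\coloneqq\int_{\R^d}|v|^2f\dd v
\]
become infinite. Golding and Henderson \cite{GH} recently ruled this out for the Coulomb kernel in dimension three, and obtained global smooth solutions for large data. They conjectured that singularities do form for sufficiently hard potentials, and asked for which potentials Pauli exclusion gives global regularity.

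Our main result, Theorem \ref{t.main} below, proves their conjecture. It also shows that hardness of the potential is not what makes singularities possible. Singularities form for all hard potentials in dimension four, for some soft potentials in dimension five, and \emph{for the collision kernel of \cite{GH} itself in every dimension $d\ge7$}.

\subsection{The Landau--Fermi--Dirac Equation}

For $d\ge3$ we consider
\begin{equation}\label{e.LFD}\tag{LFD}
(\partial_t+v\cdot\nabla_x)f=Q(f)\quad\text{in }(0,T_*)\times\T^d\times\R^d,\qquad f(0)=f_{\rm in},
\end{equation}
where, with $\tilde f\coloneqq f(1-\eps f)$ and $\Pi(z)\coloneqq\Id-z\otimes z/|z|^2$,
\begin{equation}\label{e.Q}
\begin{gathered}
Q(f)=\nabla_v\cdot\big(A[\tilde f]\nabla_vf-b[f]\tilde f\big),\\
A[g]\coloneqq\big(|z|^{\gamma+2}\Pi(z)\big)*g,\qquad b[g]\coloneqq\nabla\cdot A[g]=-(d-1)\big(|z|^\gamma z\big)*g.
\end{gathered}
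\end{equation}
The choice $\eps=1$ gives the LFD equation and $\eps=0$ gives the classical Landau equation. We treat both together. Up to a constant factor, the equation of \cite{GH} is the case $d=3$, $\gamma=-3$, $\eps=1$.

We call $\Pi(z)/|z|$ the Coulomb kernel in every dimension. It is the kernel produced by the formal weak coupling limit, since $\int k\otimes k\,|\widehat V(k)|^2\delta(k\cdot z)\dd k$ is a multiple of $\Pi(z)/|z|$ for every radial potential $V$. It should not be confused with the case $\gamma=-d$.

\subsubsection{Previous Work}

For spatially homogeneous data, global smooth solutions were constructed in \cite{GGZ} for the LFD equation with the Coulomb kernel, and in \cite{GS} for the classical equation. For the inhomogeneous LFD equation, Sampaio \cite{Sampaio} constructed global weak solutions, and \cite{GH} constructed smooth ones.

The known singular solutions come from fluid dynamics. Smooth self-similar implosions of the compressible Euler equations were discovered by Merle, Rapha\"el, Rodnianski, and Szeftel \cite{MRRS}; see also \cite{BCG,CGSS}. The monatomic gas is a degenerate case of their analysis. It was treated for $d=3$, with computer assistance, by Shao, Wang, Wei, and Zhang \cite{SWWZ}.

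The work closest to ours is that of Bedrossian, Chen, Gualdani, Ji, Vicol, and Yang \cite{BCGJVY}. They lifted the profiles of \cite{SWWZ} to singular solutions of the classical Landau equation on $\R^3$ for $\gamma\in(\sqrt3,2]$. Our overall strategy, namely finite codimension stability of an imploding local equilibrium, is theirs. Jiang, Shao, Wei, Zhang, and Zhou \cite{JSWZZ} have since treated the cutoff Boltzmann equation in the same range of $\gamma$. In the other direction, Golding, Henderson, and Silvestre \cite{GHS} showed that the known three-dimensional profiles cannot be lifted to the classical equations when $\gamma<\sqrt3$.

\subsection{Main results}

\subsubsection{Finite-Time Implosion}

We use the following notion of solution.

\begin{definition}\label{d.classical}
A solution of \eqref{e.LFD} on $[0,T_*)$ is \emph{classical} if $f\ge0$, $\eps f\le1$, and the functions $f$, $\partial_tf$, $\nabla_xf$, $\nabla_vf$, $D_v^2f$ are continuous and decay faster than any power of $|v|$, uniformly on $[0,t]\times\T^d$ for each $t<T_*$.
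\end{definition}

\begin{theorem}\label{t.main}
Fix $d\ge3$, $\eps\in\{0,1\}$, and $\gamma\ge-3$ with
\[
\gamma>\gamma_d\coloneqq\frac{2\sqrt d}{\sqrt d-1}-d.
\]
There are $r\in(1,2)$, $T_*\in(0,\infty)$, and a Schwartz function $f_{\rm in}>0$ such that \eqref{e.LFD} has a unique classical solution on $[0,T_*)$, and
\begin{equation}\label{e.rates}
\rho(t,x)\approx\big((T_*-t)^{1/r}+|x|\big)^{-d(r-1)},\qquad
\mathcal E(t,x)\approx\big((T_*-t)^{1/r}+|x|\big)^{-(d+2)(r-1)}.
\end{equation}
Moreover, $f\le\frac4{3(1+\eps)}$, and $f(t,0,v)\to\frac1{1+\eps}$ as $t\to T_*$ for every $v\in\R^d$.
\end{theorem}

The thresholds are
\[
\gamma_3=\sqrt3,\qquad\gamma_4=0,\qquad\gamma_5=-1.38\ldots,\qquad\gamma_6=-2.62\ldots,\qquad\gamma_d<-3\quad\text{for }d\ge7.
\]
The case $d=3$, $\eps=1$ is the conjecture of \cite{GH}. The singularity is unrelated to saturation: when $\eps=1$ the solution never exceeds $2/3$, and at time $T_*$ every velocity state at the origin is half occupied. The total mass and energy are finite.

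For $d\ge7$, the theorem covers every $\gamma\ge-3$, for both the quantum and the classical equation. In particular, the global existence theorem of \cite{GH} is false in these dimensions, and any proof of global regularity for the classical equation with the Coulomb kernel must use the dimension. We make no claim for $d=3$ and $\gamma\le\sqrt3$.

\subsubsection{Lifting Euler Implosions}

The isentropic Euler equations for a monatomic gas with velocity $u$ and sound speed $c$ are
\begin{equation}\label{e.Euler}
\partial_tc+u\cdot\nabla c+\tfrac1dc\,\nabla\cdot u=0,\qquad\partial_tu+u\cdot\nabla u+d\,c\nabla c=0.
\end{equation}
For $t<0$, set $\lambda\coloneqq(-rt)^{1/r}$ and $y\coloneqq x/\lambda$. Then $\lambda^{1-r}(\bar u,\bar c)(y)$ solves \eqref{e.Euler} if and only if
\begin{equation}\label{e.profile}
(r-1)\bar c+(y+\bar u)\cdot\nabla\bar c+\tfrac1d\bar c\,\nabla\cdot\bar u=0,\qquad
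(r-1)\bar u+(y+\bar u)\cdot\nabla\bar u+d\,\bar c\nabla\bar c=0.
\end{equation}

\begin{definition}\label{d.admissible}
A smooth radial solution of \eqref{e.profile} with $r\in(1,2)$ is an \emph{admissible profile} if
\begin{enumerate}[label=(\roman*)]
\item $\bar c\approx\brak y^{1-r}$ and $|\nabla^j(\bar u,\bar c)|\lesssim_j\brak y^{1-r-j}$ for all $j\ge0$;
\item for some $R_0>0$, we have $\Id+\nabla\bar u>|\nabla\bar c|\,\Id$ on $\{|y|\le R_0\}$ and $(y+\bar u)\cdot\hat y>\bar c$ on $\{|y|>R_0\}$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{t.lift}
Let $d\ge3$, $\eps\in\{0,1\}$, and $\gamma>-d/2$. Suppose that there is an admissible profile with
\[
\omega\coloneqq(d+\gamma)(r-1)-r>0.
\]
Then the conclusions of Theorem \ref{t.main} hold with this value of $r$.
\end{theorem}

At distance $\ell$ from the singularity, the Knudsen number is proportional to $\ell^\omega$. The condition $\omega>0$ therefore says that particles of thermal speed collide more and more often, relative to the time scale of the flow.

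Fast particles behave differently. Let $\xi=(v-u)/c$. Transport of a local Gaussian weight produces a term of size $|\xi|^3$, while collisions dissipate $|\xi|^{\gamma+2}$. When $\gamma\ge1$, as in \cite{BCGJVY}, the second controls the first. When $\gamma<1$ it does not, however small the Knudsen number: fast particles leave the hot core and cross regions that are colder by an unbounded factor.

Following Caflisch \cite{Caflisch} (see also \cite{GMM,DL}), we split the perturbation into a Gaussian part and a tail. The key observation is that the implosion itself damps the tail. The weight $\exp(\Lambda\brak{\lambda^{r-1}v})$ is independent of $x$ and weaker than every local Gaussian of the flow. Because $\lambda\to0$, it decreases in time fast enough to absorb the transport of any polynomial weight in $\xi$, at all scales at once; see \eqref{e.key}. Decreasing weights are a classical tool for short-time existence \cite{Ukai}. Here the weight is self-similar, so it lasts up to the singular time.

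\subsubsection{Profiles}

To apply Theorem \ref{t.lift}, we need the following auxiliary fact.

\begin{proposition}\label{p.profiles}
For each $d\ge3$, there are admissible profiles with $r$ arbitrarily close to $r_*\coloneqq2\sqrt d/(\sqrt d+1)$.
\end{proposition}

For $d=3$ this is due to \cite{SWWZ}. The constructions in \cite{MRRS,SWWZ} require a certain constant attached to $r=r_*$ to be nonzero, which is checked numerically. We avoid this by using the sparseness of the zeros of a bounded holomorphic function.

Theorem \ref{t.main} follows at once. Indeed, $\gamma>\gamma_d$ means that $\omega>0$ for $r$ close to $r_*$, and the values of $\gamma_d$ above, together with $\gamma\ge-3$, give $\gamma>-d/2$.

\subsection{Notation}

We write $\brak v=(1+|v|^2)^{1/2}$, $\hat v=v/|v|$, and $\cT=\partial_t+v\cdot\nabla_x$. The letters $C$ and $c_0$ denote large and small positive constants. We write $X\lesssim Y$ for $X\le CY$, and $X\approx Y$ if also $Y\lesssim X$. A function of velocity is \emph{microscopic} if its integrals against $1$, $v$, and $|v|^2$ vanish. This property is preserved by differentiation in $t$, $x$, and $v$. By the conservation laws, $Q$ and its Fr\'echet derivatives take microscopic values.

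\subsection{Organization of the paper}

Section \ref{s.prelim} collects estimates on the collision operator. Section \ref{s.profiles} proves Proposition \ref{p.profiles} and is independent of the rest. Sections \ref{s.Euler} and \ref{s.linear} study the linearized fluid and kinetic equations. Section \ref{s.construction} proves Theorem \ref{t.lift}. Appendix \ref{s.appendix} records a solvability statement for the linearized system.

\section{Preliminaries}\label{s.prelim}

In this section, $\gamma>-d/2$ and all functions depend only on a velocity variable $\xi$. Fix the equilibrium
\begin{equation}\label{e.mu}
\mu(\xi)\coloneqq\frac1{e^{\beta|\xi|^2}+\eps},\qquad\text{with $\beta>0$ chosen so that}\qquad\int|\xi|^4\tilde\mu=d\int|\xi|^2\tilde\mu.
\end{equation}
Then $\nabla\mu=-2\beta\xi\tilde\mu$ and $Q(\mu)=0$. Let $\cG$ be the class of smooth functions each of whose derivatives is bounded by a polynomial times $\mu$. The operator $Q$ is a linear combination of the four \emph{monomials}
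\[
\fq_1=\nabla\cdot(A[f_1]\nabla f_2),\quad\fq_2=\nabla\cdot(b[f_1]f_2),\quad\fq_3=\nabla\cdot(A[f_1f_2]\nabla f_3),\quad\fq_4=\nabla\cdot(b[f_1]f_2f_3),
\]
evaluated at $f_i=f$.

\subsection{Bounds on the coefficients}

Set
\[
|p|_A^2\coloneqq\xx^\gamma\big(|p|^2+|\xi\wedge p|^2\big),\qquad\norm g_*\coloneqq\norm{\xx^{m_0}g}_{L^2},\qquad m_0\coloneqq d+|\gamma|+4.
\]

\begin{lemma}\label{l.coeff}
We have
\[
|A[g]p\cdot p'|\lesssim\norm g_*|p|_A|p'|_A,\qquad|b[g]|\lesssim\xx^{\gamma+1}\norm g_*,\qquad|\nabla\cdot b[g]|\lesssim\xx^\gamma\norm g_*.
\]
Moreover, $A[\tilde\mu]p\cdot p\gtrsim|p|_A^2$, and the radial field $b[\mu]$ satisfies $b[\mu]\cdot\xi\le-c_0\xx^{\gamma+2}$ for large $|\xi|$.
\end{lemma}

\begin{proof}
Let $z=\xi-\xi_*$. Since $|z|^\gamma\in L^2_{\rm loc}$, we have $\int|z|^\gamma\brak{\xi_*}^2|g(\xi_*)|\dd\xi_*\lesssim\xx^\gamma\norm g_*$. The upper bounds follow from this and the identity
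\[
|z|^{\gamma+2}\Pi(z)p\cdot p=|z|^\gamma|\xi\wedge p-\xi_*\wedge p|^2.
\]
Integrating the identity over $\{|\xi_*|\le2,\ |z|\ge1\}$ gives the lower bound. The last claim follows from $z\cdot\xi=|z|^2+z\cdot\xi_*$.
\end{proof}

\subsection{The linearized operator with Gaussian weight}

Let $L$ be the linearization of $Q$ at $\mu$:
\begin{equation}\label{e.L}
Lg=\nabla\cdot\big(A[\tilde\mu]\nabla g-(1-2\eps\mu)b[\mu]g\big)+\nabla\cdot\big(A[(1-2\eps\mu)g]\nabla\mu-b[g]\tilde\mu\big).
\end{equation}
For $g=\tilde\mu\vartheta$, it can also be written as
\begin{equation}\label{e.L2}
Lg=\nabla\cdot\int|z|^{\gamma+2}\Pi(z)\,\tilde\mu\tilde\mu_*(\nabla\vartheta-\nabla\vartheta_*)\dd\xi_*.
\end{equation}
In particular, $L$ vanishes on $\tilde\mu\operatorname{span}\{1,\xi,|\xi|^2\}$. Define
\[
\norm g_{\sG}^2\coloneqq\int\frac{g^2}{\tilde\mu},\qquad\norm g_{\sG_+}^2\coloneqq\int\frac{|\nabla g|_A^2+\xx^{\gamma+2}g^2}{\tilde\mu},
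\]
and let $\sG_-$ be the dual of $\sG_+$ with respect to the inner product of $\sG$. The next lemma is of a standard type; compare \cite{Guo,Lemou}.

\begin{lemma}\label{l.gauss}
\begin{enumerate}[label=(\roman*)]
\item A monomial with all arguments but one fixed in $\cG$ is bounded from $\sG_+$ to $\sG_-$.
\item If $g$ is microscopic, then $\brak{Lg,g}_{\sG}\le-c_0\norm g_{\sG_+}^2$.
\item If $\zeta\in\cG$ is microscopic, then $Lg=\zeta$ has a microscopic solution $g=L^{-1}\zeta$ with $\xx^j\nabla^ig\in\sG$ for all $i,j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from one integration by parts and Lemma \ref{l.coeff}, since $|\nabla\log\tilde\mu|_A\lesssim\xx^{\gamma/2+1}$.

For (ii), write $g=\tilde\mu\vartheta$. Integrating $\vartheta^2$ against $\nabla\cdot(\xi\xx^\gamma\mu)$ gives, for some $R$,
\begin{equation}\label{e.Hardy}
\norm g_{\sG_+}^2\approx\int\big(|\nabla\vartheta|_A^2+\xx^{\gamma+2}\vartheta^2\big)\tilde\mu\lesssim\int|\nabla\vartheta|_A^2\tilde\mu+\int_{B_R}\vartheta^2.
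\end{equation}
By \eqref{e.L2},
\[
-\brak{Lg,g}_{\sG}=\frac12\iint|z|^{\gamma+2}\tilde\mu\tilde\mu_*|\Pi(z)(\nabla\vartheta-\nabla\vartheta_*)|^2.
\]
This vanishes only if $\nabla\vartheta-\nabla\vartheta_*$ is parallel to $z$, that is, only if $\vartheta\in\operatorname{span}\{1,\xi,|\xi|^2\}$. Expanding the square and integrating the cross term by parts in both variables, we find $-\brak{Lg,g}_{\sG}\ge c_0\norm g_{\sG_+}^2-C\norm{\xx^Cg}_{L^2}^2$. The last norm is compact on $\sG_+$, so (ii) follows by the usual contradiction argument.

For (iii), the Lax--Milgram theorem gives a microscopic solution $g\in\sG_+$. By \eqref{e.L2} and Lemma \ref{l.coeff}, $|\nabla\cdot(\tilde\mu A[\tilde\mu]\nabla\vartheta)|\lesssim\xx^C\mu$. Test this with $\vartheta e^{2\Psi}$, where $\Psi=\min(\eta|\xi|^2,N)$. Since $|\nabla\Psi|_A^2\lesssim\eta^2\xx^{\gamma+2}$, inequality \eqref{e.Hardy} bounds $e^\Psi g$ in $\sG_+$ uniformly in $N$ if $\eta$ is small. Thus $e^{\eta|\xi|^2}g\in\sG_+$. Interior elliptic estimates for \eqref{e.L} on balls of radius $\xx^{-1}$ lose only powers of $\xx$, and give the derivative bounds by induction.
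\end{proof}

\subsection{The linearized operator with tail weights}

Fix $C_0\ge1$ and $\Lambda\ge1$. For $0\le\theta\le C_0$ and $|\xi_0|\le C_0$, set
\[
\Phi\coloneqq m\log\xx+\Lambda\brak{\theta(\xi+\xi_0)},\qquad n\coloneqq1+\frac{\theta^2\xx^2}{\brak{\theta(\xi+\xi_0)}}\lesssim\xx,
\]
\[
\norm h_{\sE^m}^2\coloneqq\int h^2e^{2\Phi},\qquad\norm h_{\sE^m_+}^2\coloneqq\int\big(|\nabla h|_A^2+n\xx^\gamma h^2\big)e^{2\Phi}.
\]
Let $\sE^m_-$ be the dual of $\sE^m_+$ with respect to $\sE^m$. The following estimates are close to those of \cite{CTW}. What matters here is their uniformity in $\theta$ and $\xi_0$.

\begin{lemma}\label{l.tail}
There is $m_1>m_0+|\gamma|$, independent of $\Lambda$, such that for each $m\ge m_1$ and some $0\le\chi_*\in C_c^\infty$,
\begin{align}
\brak{Lh-\chi_*h,h}_{\sE^m}&\le-c_0\norm h_{\sE_+^m}^2,\label{e.t1}\\
\norm{\fq_1(\phi,h)}_{\sE_-^m}&\lesssim\norm\phi_*\norm h_{\sE_+^m},\label{e.t2}\\
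\norm{\fq_2(\phi,h)}_{\sE_-^m}&\lesssim\norm\phi_*\norm{\xx^{\gamma/2+1}h}_{\sE^m}\le\norm\phi_*\norm h_{\sE_+^{m+1}},\label{e.t3}\\
|\brak{\fq_2(\phi,h),h}_{\sE^m}|&\lesssim\norm\phi_*\norm h_{\sE_+^m}^2.\label{e.t4}
\end{align}
The constants and $\chi_*$ depend on $m$, $\Lambda$, and $C_0$, but not on $\theta$ or $\xi_0$.
\end{lemma}

\begin{proof}
Direct computation gives $|\nabla\Phi|\lesssim n/\xx$ and $|\nabla\Phi|_A^2\lesssim n\xx^{\gamma-1}$. Then \eqref{e.t2} and \eqref{e.t3} follow from Lemma \ref{l.coeff} and an integration by parts. For any vector field $B$,
\begin{equation}\label{e.drift}
-\brak{\nabla\cdot(Bh),h}_{\sE^m}=\int\big(B\cdot\nabla\Phi-\tfrac12\nabla\cdot B\big)h^2e^{2\Phi},
\end{equation}
which gives \eqref{e.t4}.

For \eqref{e.t1}, take $B=(1-2\eps\mu)b[\mu]$. For large $|\xi|$, the parenthesis in \eqref{e.drift} is at most $\xx^\gamma\big(C-c_0m-c_0\Lambda(n-1)\big)$, with constants independent of $m$ and $\Lambda$. This is at most $-c_0n\xx^\gamma$ if $m\ge m_1$. The diffusion in \eqref{e.L} contributes at most
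\[
\int\big(-c_0|\nabla h|_A^2+Cn\xx^{\gamma-1}h^2\big)e^{2\Phi},
\]
and the nonlocal terms contribute at most $C\norm h_*\norm h_{\sE^m_+}$. Outside a large ball the errors are absorbed, and inside it they are dominated by $\chi_*$.
\end{proof}

\section{Imploding Profiles}\label{s.profiles}

In this section, we prove Proposition \ref{p.profiles}. The notation introduced here is not used later. The phase portrait is that of \cite{MRRS,SWWZ}. The difficulty is to choose $r$ so that the solution which is regular at the origin crosses the sonic point smoothly and in the right direction.

\subsection*{Step 1: The Inner Trajectory}

Write $\bar u=-wy$ and $\bar c=\sigma|y|$, and let a prime denote ${\rm d}/{\rm d}\log|y|$. Then \eqref{e.profile} becomes
\[
(1-w)\sigma'-\tfrac1d\sigma w'+(r-2w)\sigma=0,\qquad(1-w)w'-d\sigma\sigma'+w(r-w)-d\sigma^2=0.
\]
Set $\delta=1/d$, $a=1-r/2$, $w=r/2-az$, and $\sigma=a\sqrt S$. Define $q$ and $p\ge0$ by
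\[
q=\frac{r^2}{(2-r)^2}=d-(d-1)p^2.
\]
As $r$ increases from $1$ to $r_*$, $p$ decreases from $1$ to $0$. With $e=(1-\delta)(z^2-p^2)$ and $\Delta=(1+z)^2-S$, we obtain
\begin{equation}\label{e.zS}
\Delta z'=(1+z)(q-z^2)-d(1-z)S=d(1-z)(S_2-S),\qquad\Delta S'=2S(S-S_1),
\end{equation}
where
\[
S_1=(1+z)^2+e,\qquad S_2=(1+z)^2+\frac{1+z}{1-z}\,e=\frac{\delta(1+z)(q-z^2)}{1-z}.
\]
The \emph{sonic point} is $P=(p,(1+p)^2)$. After multiplication by $-\Delta$, the vector field has a Jacobian at $P$ with trace $-2(d+1)(1+p)$ and determinant $8(d-1)p^2(1+p)^2$. Since $(d+1)^2\ge8(d-1)$, the point $P$ is a sink with distinct real eigenvalues for $0<p<1$.

Near the origin, use $\zeta=\sigma^{-2}$ and $W=w/(r-1)$. Multiplying the vector field by $1-\zeta(1-w)^2$ gives the polynomial system
\begin{equation}\label{e.poly}
\begin{aligned}
\dot\zeta&=2\zeta\big(1-\zeta\,[r-(2+(1-\delta)r)w+(2-\delta)w^2]\big),\\
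\dot W&=\zeta W(1-w)(r-w)-d(W-1).
\end{aligned}
\end{equation}
The point $(0,1)$ is a saddle with eigenvalues $2$ and $-d$. We call the branch $\zeta>0$ of its unstable manifold the \emph{inner trajectory}. It depends analytically on $r$. Along it, $\zeta\approx|y|^2$ and $W$ are analytic functions of $|y|^2$ near $0$, so the profile is smooth at the origin.

For $r\in(1,r_*]$, we have $W=1+\frac{2-r}{d+2}\zeta+O(\zeta^2)$. Hence the inner trajectory starts in the region
\[
\{p<z<1,\ S_1<S<S_2\},
\]
where $\Delta$, $z'$, and $S'$ are negative. On $S=S_2$ we have $z'=0>S'$. On $S=S_1$ we have $S'=0>z'$, and $S_1$ is increasing. The region is therefore invariant, and the inner trajectory converges to $P$.

\subsection*{Step 2: The Inner Trajectory Is Not Always Analytic}

Call $r$ \emph{regular} if the inner trajectory lies, near $P$, on an analytic curve tangent to the slow eigendirection. We claim that no open subinterval of $(1,r_*)$ consists of regular values.

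Let $\Gamma(t)$ be the inner trajectory of \eqref{e.poly}, normalized by $\zeta\sim e^{2t}$ as $t\to-\infty$. Let $-\lambda_1$ be the slow eigenvalue at $P$. For $t_0$ large, locally uniformly in $r$, the point $\Gamma(t_0)$ is so close to $P$ that
\[
j(r)\coloneqq\Gamma(t_0+2\pi i/\lambda_1)-\Gamma(t_0)
\]
is defined. It is analytic in $r\in(1,r_*)$, and whether it vanishes does not depend on $t_0$. If $r$ is regular, the flow on the analytic curve is analytically linearizable, so $j(r)=0$. An interval of regular values would therefore force $j=0$ on all of $(1,r_*)$.

At $r=1$, system \eqref{e.poly} reads $\dot\zeta=2\zeta(1-\zeta)$, $\dot W=\zeta W-d(W-1)$. The inner trajectory converges to the sink $(1,\frac d{d-1})$, where $\lambda_1=2$, and $j$ is continuous up to $r=1$. If $j(1)=0$, then $W(\zeta)$ is single-valued and bounded near $\zeta=1$, hence holomorphic there. Since $W(\zeta)$ solves a linear equation whose only finite singular points are $0$ and $1$, it is entire. However, its Taylor coefficients satisfy $W_0=1$ and $(2k+d)W_k=(2k-1)W_{k-1}$, so its radius of convergence is $1$. This proves the claim.

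\subsection*{Step 3: A Normal Form for Small $p$}

Define $Z$ by $S=S_2\frac{1-Z}{1+Z}$. From \eqref{e.zS} and $S_2-S_1=2ze/(1-z)$,
\[
\frac{{\rm d}\log S}{{\rm d}z}=-\frac{2\delta}{1-z}+\frac{2ze}{(1-z^2)(q-z^2)}\Big(1+\frac1Z\Big),\qquad
\frac{{\rm d}\log S_2}{{\rm d}z}=\frac2{1-z^2}-\frac{2z}{q-z^2}.
\]
Subtracting and using $e=\delta(q-z^2)-(1-z^2)$, we find
\[
(1-z^2)Z\frac{{\rm d}Z}{{\rm d}z}=(1-Z^2)\Big[(1+\delta)Z-\frac{ze}{q-z^2}\Big].
\]
This equation is invariant under $(z,Z)\mapsto(-z,-Z)$. We therefore set $X=z^2$, $E=p^2$, and $Z=z(X-E)Y$, and obtain
\begin{equation}\label{e.Y}
X(X-E)\frac{{\rm d}Y}{{\rm d}X}=F\coloneqq\frac{1-X(X-E)^2Y^2}{2(1-X)}\Big[1+\delta-\frac{1-\delta}{(q-X)Y}\Big]-\frac{3X-E}2Y.
\end{equation}
On either side of $z=p$, for small $z>0$,
\begin{equation}\label{e.between}
S\text{ lies between }S_1\text{ and }S_2\iff0<Y<\frac{1-\delta}{(1-z)S_1+ze}=1-\delta+O(z+p).
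\end{equation}

At $X=E=0$, we have $F=\frac{1+\delta}2(1-Y_0/Y)$ with $Y_0=\frac{\delta(1-\delta)}{1+\delta}$. Let $F_0=\frac{1+\delta}{2Y_0}$. Choose a small closed disc $D\subset\mathbb C$ centered at $Y_0$, and then $\eta>0$, so that the following hold for $|X|,|E|\le\eta$:
\begin{itemize}
\item $\Re F_Y\ge F_0/2$ on $D$;
\item $|\arg(F/(Y-Y_0))|\le\pi/12$ on $\partial D$, so that $F$ has exactly one zero in $D$;
\item for real $X,E$ and $Y\in(0,2]\setminus D$, $F$ has the sign of $Y-Y_0$ and is bounded away from zero.
\end{itemize}

As is customary for unfolded saddle-nodes \cite{RT}, we introduce a complex time $s$ by
\[
X=\frac E{1-e^{Es}},\qquad\text{so that}\qquad\frac{{\rm d}Y}{{\rm d}s}=F.
\]
For $R$ large and $|E|$ small, $|X|\le\eta$ whenever $s$ is at distance at least $R/2$ from $2\pi iE^{-1}\mathbb Z$. Call a polygonal path in this set \emph{descending} if its direction is always within $\pi/3$ of the negative real direction. By the second property above, a solution that starts in $D$ stays in $D$ along any descending path.

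Let $Y_{\rm in}$ be the inner trajectory. By \eqref{e.between} and the third property, we may fix $R$ so that $Y_{\rm in}\in D$ for real $s\le-R$ and all small $E\ge0$. Its value at $s=-R$ is holomorphic in $E$ near $0$.

For small $E$ with $\Re E>0$, the exponent $-F_Y/E$ of \eqref{e.Y} at $X=0$ is not a positive integer. By the Briot--Bouquet theorem, there is a unique solution $Y_{\rm sep}$ that is holomorphic at $X=0$ with $Y_{\rm sep}(0)\in D$, and it depends holomorphically on $E$. Along the ray $\arg s=-\frac12\arg E$, we have $X\to0$ as $|s|\to\infty$. Continue $Y_{\rm sep}$ along this ray from infinity to $|s|=4R$, then straight to $iR$, and then straight to $-R$. This path is descending. Consequently,
\[
J(E)\coloneqq(Y_{\rm in}-Y_{\rm sep})\big|_{s=-R}
\]
is bounded and holomorphic on a half-plane $\{\Re(1/E)>C\}$.

\subsection*{Step 4: Crossing the Sonic Point}

Now let $E>0$. The strip $0\le\Im s\le\pi/E$ corresponds to $\Im X\ge0$. Its upper edge is the interval $0<X<E$, the negative real axis is $X>E$, and $X\to E$ as $\Re s\to-\infty$.

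Using descending lines of slope $0$ and $1$, we extend $Y_{\rm sep}$, with values in $D$, to the strip minus the triangle $\{|\Re s|+\Im s<R\}$. It is real on the upper edge. As $\Re s\to-\infty$, both $Y_{\rm sep}$ and $Y_{\rm in}$ converge exponentially to the zero $Y_E\in D$ of $F|_{X=E}$. In particular, $Y_{\rm in}$ extends across the whole strip when $\Re s$ is very negative.

Let $F_E=F_0+O(E)$ be the value of $F_Y$ at $X=E$, $Y=Y_E$. The difference $V=Y_{\rm in}-Y_{\rm sep}$ solves $V_s=\bar FV$, where $\bar F$ is the mean of $F_Y$ between the two solutions. Hence
\[
V=(K+o(1))e^{F_Es}\quad\text{as }\Re s\to-\infty,\qquad K=J\exp\Big(F_ER-\int_{-\infty}^{-R}(\bar F-F_E)\dd s\Big).
\]
On the real axis $Y_{\rm in}$ is real, so $|\Im\bar F|\lesssim|V|\lesssim e^{F_0(s+R)/2}$ uniformly in $E$. Thus, on the upper edge, $V=(K_1+o(1))e^{F_E\Re s}$, where $K_1=Ke^{i\pi F_E/E}$ satisfies, wherever $J\ne0$,
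\begin{equation}\label{e.phase}
\arg K_1=\arg J+\frac{\pi F_0}E+O(1).
\end{equation}
The error is continuous in $E$.

Suppose that $K_1$ is real. On the upper edge, $Y_{\rm in}$ and its complex conjugate are then two solutions whose difference is $o(e^{F_E\Re s})$, so they coincide. Thus $Y_{\rm in}$ is bounded, and real on both sides of $X=E$. By reflection it is holomorphic at $X=E$. Along this curve, for small $p$,
\begin{equation}\label{e.cross}
S_2-S=(z^2-p^2)\frac{2zYS_2}{1+Z},\qquad\Delta=-(z^2-p^2)\big(1-\delta+O(p)\big)\qquad\text{near }z=p.
\end{equation}
The eigenvalue along the curve is therefore $O(p^2)$, so it is the slow one, and $r$ is regular.

If $J$ vanished identically, every $r$ close to $r_*$ would be regular, contradicting Step 2. Hence one of the two bounded holomorphic functions $J(E)\pm\overline{J(\bar E)}$ is not identically zero. Its positive zeros $E_j$ satisfy the Blaschke condition in the variable $1/E$, namely $\sum_jE_j<\infty$. So there are arbitrarily long and arbitrarily distant intervals of $1/E$ on which $\Re J$ or $\Im J$ does not vanish. On such an interval, $\arg J$ varies by at most $\pi$. By \eqref{e.phase}, there are arbitrarily small $E>0$ with
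\[
K_1<0.
\]
Fix such an $E$. By \eqref{e.zS} and \eqref{e.cross}, $z'$ is an analytic, negative function of $z$ near $p$. The profile thus crosses $P$ smoothly at a finite radius $R_0$, with $\Delta'>0$.

\subsection*{Step 5: The Outer Trajectory}

After the crossing, $\Re s$ increases along the upper edge, and $Y_{\rm in}<Y_{\rm sep}$ because $K_1<0$. The difference grows exponentially until $Y_{\rm in}$ leaves $D$ on the left. After that, $F\le-c_0$, so $Y_{\rm in}$ reaches $0$ at some $z_1\in(0,p)$. Until then, $S_2<S<S_1<(1+z)^2$ by \eqref{e.between}.

The trajectory now lies in $\{z\ge z_1,\ 0<S\le S_2(z_1)\}$. There, $\Delta$ and $S_1-S$ are bounded below by positive constants, $z'\ge0$ on $z=z_1$, and $z'<0$ for large $z$. So the trajectory stays in this set, $S\to0$ exponentially, and $z\to\sqrt q$. In other words, $(w,\sigma)\to(0,0)$. The linearization at this point is $-r\,\Id$. By Poincar\'e's linearization theorem, $w$ and $\sigma$ are analytic functions of $|y|^{-r}$, and $\sigma\approx|y|^{-r}$ since $\sigma'/\sigma=-r+O(|y|^{-r})$. This proves Definition \ref{d.admissible}(i). The second part of (ii) is the inequality $\Delta>0$.

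\subsection*{Step 6: Repulsivity}

On $0<|y|<R_0$, put $n=1+z$, $m=\sqrt S-n>0$, and $k=d+1-(d-1)z$. The eigenvalues of $\Id+\nabla\bar u$ are $an$ and $a(n+z')<an$. The radial derivative of $\bar c$ is $a\sqrt S\,e/(m(m+2n))>0$. It remains to show that
\[
a(n+z')-|\nabla\bar c|=-a(m+m')=a\Big(k-\frac{e\,((d+1)n+m)}{m(m+2n)}\Big)
\]
is positive. This holds at the origin, and at $R_0$ because $\Delta'>0$ there. In between, it has the sign of
\[
\Psi=\log\frac{km(m+2n)}{e\,((d+1)n+m)}.
\]
Suppose that $\Psi=0$ at some point. There, $m'=-m$ and $m\le(d+1)e/(2k)$. Since $e\le z$ and $k\ge\max\{2,(d+1)(1-z)\}$, we get $m\le(d+1)z/4$ and $m(1-z)\le z/2$. By \eqref{e.zS},
\[
-z'=d\,\frac{2zn-m(1-z)}{(d+1)n+m}\ge\frac d{d+1}\cdot\frac{3/2+2z}{1+5z/4}\,z>z.
\]
Therefore,
\[
\Psi'=-m\Big[\frac1m+\frac1{m+2n}-\frac1{(d+1)n+m}\Big]-z'\Big[\frac{d-1}k+\frac{d+1}{(d+1)n+m}-\frac2{m+2n}+\frac{2z}{z^2-p^2}\Big]>-2-\frac{2z'}z>0.
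\]
So $\Psi$ has no first zero. This proves Proposition \ref{p.profiles}. \qed

\section{The Linearized Euler Equations}\label{s.Euler}

From now on, we fix an admissible profile with $\omega>0$. We take the torus to have side $8$ and solve
\begin{equation}\label{e.scaled}
\cT f=\kappa_0^{-1}Q(f)\qquad\text{for }t\in[-T,0),\qquad T\coloneqq\kappa_0^2,
\end{equation}
with $\kappa_0$ small. This loses no generality: $f(N_1N_2t,N_1x,v/N_2)$ solves \eqref{e.LFD} on the torus of side $8/N_1$ if $N_2^{d+\gamma-1}=N_1/\kappa_0$. The parameter $\kappa_0$ is chosen last, and no implicit constant in Sections \ref{s.Euler}--\ref{s.construction} depends on it, except in the final uniqueness argument.

\subsection{The background flow}

Let $0\le\chi\le1$ be smooth, equal to $1$ on $B_2$, and supported in $B_3$. Set
\[
u=\chi\lambda^{1-r}\bar u(y),\qquad c=\chi\lambda^{1-r}\bar c(y)+1-\chi,\qquad\xi=\frac{v-u}c,\qquad M=\mu(\xi).
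\]
In the variable $\xi$, each monomial is multiplied by $c^{d+\gamma}$. So $Q(M)=0$, and the linearization of $\kappa_0^{-1}Q$ at $M$ is $\bL\coloneqq\kappa_0^{-1}c^{d+\gamma}L$.

Choose $R_1>R_0$ so that the matrix inequality in Definition \ref{d.admissible}(ii) holds on $|y|\le R_1$. Let $\vartheta$ increase smoothly from $0$ on $[0,R_0]$ to $1$ on $[R_1,\infty)$. For a large $\Lambda_0$, define
\[
\bar\ell(0)=1,\qquad\frac{R\,\bar\ell'(R)}{\bar\ell(R)}=\vartheta(R)(1-\Lambda_0R^{-r}).
\]
Then $\bar\ell(R)\approx\brak R$. Let $\varrho(x)=|x|$ on $B_3$, extended smoothly to the torus with $\varrho\ge3$ elsewhere. The local length scale, time scale, and Knudsen number are
\[
\ell\coloneqq\lambda\bar\ell(\varrho/\lambda)\approx\lambda+|x|,\qquad\tau\coloneqq\ell^r,\qquad\kappa\coloneqq\kappa_0\ell^\omega.
\]
By Definition \ref{d.admissible}(i) and \eqref{e.Euler},
\begin{equation}\label{e.symbols}
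c\approx\frac\ell\tau,\qquad\frac{c^{d+\gamma}}{\kappa_0}\approx\frac1{\kappa\tau},\qquad
|\partial_t^i\nabla^j(u,c)|\lesssim\frac c{\tau^i\ell^j},\qquad|\partial_t^i\nabla^j\ell|\lesssim\frac\ell{\tau^i\ell^j}\qquad(i\le1).
\end{equation}
In particular, $|\cT\xi|\lesssim\xx^2/\tau$ and $|\cT\log\ell|+|\cT\log c|\lesssim\xx/\tau$.

Let $\psi=(\psi_0,\dots,\psi_{d+1})$ be an orthonormal basis of $\operatorname{span}\{1,\xi,|\xi|^2\}$ in $L^2(\tilde\mu\dd\xi)$, where $\psi_0$ and $\psi_j$, $1\le j\le d$, are positive multiples of $|\xi|^2$ and $\xi_j$. For $W(t,x)\in\R^{d+2}$, define
\[
\cM W\coloneqq\tilde\mu(\xi)\,\psi(\xi)\cdot W,\qquad\cP g\coloneqq\int g\,\psi\dd\xi.
\]
The linearized Euler operator is
\[
\cD W\coloneqq\cP\cT\cM W=\partial_tW+\cA_j\partial_jW+\mathcal BW,\qquad\cA_j=u_j\Id+cJ(e_j),
\]
where $|\nabla^j\mathcal B|\lesssim\tau^{-1}\ell^{-j}$ and $J(\eta)=\int(\eta\cdot\xi)\psi\otimes\psi\,\tilde\mu$. By \eqref{e.mu}, the only nonzero entries of $J(\eta)$ are $J_{0j}=J_{j0}=\eta_j$, $1\le j\le d$. Its operator norm is thus $|\eta|$.

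We also use these objects on $\R^d$, with $\chi\equiv1$ and $\varrho=|x|$. The two versions agree on $B_2$.

\subsection{Dissipativity at high order}

For $\alpha\in[0,\omega+r]$, set
\[
\dm\coloneqq\ell^{-2\alpha-d}\dd x,\qquad\norm W_j^2\coloneqq\sum_{i\le j}\int|\ell^i\nabla^iW|^2\dm.
\]
We cover space by balls $\fB$ of radius $c_0\ell$ with bounded overlap. On each of them $\ell$ and $c$ are essentially constant. Interpolation on these balls shows that $\norm W_j^2$ is equivalent to
\[
(W,W)_j\coloneqq\int\big(|\ell^j\nabla^jW|^2+|W|^2\big)\dm.
\]
As in \cite{MRRS,CGSS}, repulsivity of the profile damps high derivatives.

\begin{lemma}\label{l.Euler}
If $\Lambda_0$ and then $j$ are large, then, on $\R^d$ or (for small $T$) on the torus,
\[
\frac{\rm d}{{\rm d}t}(W,W)_j+c_0\norm{\tau^{-1/2}W}_j^2\le C\norm{\tau^{-1/2}W}_0^2+2(\cD W,W)_j.
\]
\end{lemma}

\begin{proof}
We first show that, for unit vectors $\eta$,
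\begin{equation}\label{e.Sigma}
\Sigma(\eta)\coloneqq\eta_i\eta_l\,\partial_i\cA_l-(\partial_t+\cA_l\partial_l)\log\ell\ge c_0\tau^{-1}\Id.
\end{equation}
In the self-similar region, with $N\coloneqq(y+\bar u)\cdot\hat y+\bar cJ(\hat y)$,
\[
\lambda^r\Sigma=1+\eta\cdot\nabla\bar u\,\eta+(\eta\cdot\nabla\bar c)J(\eta)-(\bar\ell'/\bar\ell)N.
\]
On $|y|\le R_1$, the first three terms have a positive sum. The last term is nonnegative there, since $\bar\ell'\le0$, and $N\ge0$ where $\bar\ell'\ne0$. On $|y|\ge R_1$, we have $N\ge c_0|y|$ and $N/|y|=1+O(|y|^{-r})$, so $\lambda^r\Sigma\ge(c_0\Lambda_0-C)|y|^{-r}$. On the torus outside $B_2$, we have $-\partial_t\log\ell=\Lambda_0\varrho^{-r}$, and the other terms are bounded independently of $\Lambda_0$ once $T$ is small. This proves \eqref{e.Sigma}.

Now differentiate the equation $j$ times and put $Z=\nabla^{j-1}W$. In the time derivative of $\int|\ell^j\nabla^jW|^2\dm$, the top order terms proportional to $j$ are
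\[
-2j\int\ell^{2j}\Big[(\partial_i\cA_l)\partial_lZ\cdot\partial_iZ-\big((\partial_t+\cA_l\partial_l)\log\ell\big)\partial_iZ\cdot\partial_iZ\Big]\dm.
\]
By \eqref{e.Sigma} and G\aa rding's inequality, applied with a partition of unity subordinate to the balls $\fB$, this is at most
\[
-c_0j\norm{\tau^{-1/2}\ell^j\nabla^jW}_0^2+C_j\norm{\tau^{-1/2}W}_{j-1}^2,
\]
with $c_0$ independent of $j$. The other top order terms have constants independent of $j$, and are absorbed for large $j$. Interpolation handles the lower order terms.
\end{proof}

We fix $\Lambda_0$, and an integer $k\ge2d+8$ such that the lemma applies for $j=k-1$ and $j=k$.

\subsection{The unstable modes}

On $\R^d$, in the variables $s=-\log\lambda$ and $y$, we have $\lambda^r\cD=\partial_s-\cL$ with $\cL$ independent of $s$. Let $\alpha'\coloneqq(\omega+r)/2$, and let $Y$ be the Hilbert space with norm
\[
\norm W_Y^2\coloneqq\int\big(|\bar\ell^{k-1}\nabla^{k-1}W|^2+|W|^2\big)\bar\ell^{-2\alpha'-d}\dd y.
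\]

\begin{lemma}\label{l.dichotomy}
There are $\alpha\in(\omega/2,\min\{\omega,\alpha'\})$, a finite rank projection $P_u$ on $Y$, and a space $Y_c\subset C_c^\infty$ with $\dim Y_c=\operatorname{rank}P_u$, with the following property. Suppose that $\partial_sW=\cL W+F$ on $[s_0,s_1)$ and $W(s_0)\in Y_c$. Suppose also that either $P_uW(s_1)=0$, or $s_1=\infty$ and $e^{\alpha s}\norm W_Y$ is bounded. Then
\[
e^{\alpha s_0}\norm{W(s_0)}_Y+\norm{e^{\alpha s}W}_{L^2_sY}\lesssim\norm{e^{\alpha s}F}_{L^2_sY}.
\]
\end{lemma}

\begin{proof}
The system is symmetric hyperbolic, so it preserves $C_c^\infty$. Lemma \ref{l.Euler}, with exponent $\alpha'$, gives
\[
\brak{(\cL+\alpha')W,W}_Y\le C\int|W|^2\bar\ell^{-r-2\alpha'-d}\dd y\eqqcolon\brak{KW,W}_Y.
\]
Thus $\cL$ generates a semigroup on $Y$, and $\norm{e^{s(\cL-K)}}\le e^{-\alpha's}$. The operator $K$ is compact by Rellich's theorem and the extra decay $\bar\ell^{-r}$. By Duhamel's formula, $e^{s\cL}-e^{s(\cL-K)}$ is compact.

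By the spectral theorem for such semigroups \cite[Theorem V.3.1]{EN}, for each $\alpha<\alpha'$ the spectrum of $\cL$ in $\{\Re z\ge-\alpha\}$ consists of finitely many eigenvalues of finite multiplicity. On the complementary invariant subspace, the growth bound is less than $-\alpha$. Choose $\alpha$ in the stated interval with no eigenvalue on $\Re z=-\alpha$, and let $P_u$ be the spectral projection. By density, there is $Y_c\subset C_c^\infty$ that $P_u$ maps isomorphically onto the range of $P_u$.

Under either hypothesis, $P_uW(s)=-\int_s^{s_1}e^{(s-s')\cL}P_uF(s')\dd s'$. This bounds $P_uW$, and hence $W(s_0)\in Y_c$. The forward Duhamel formula and Young's inequality then bound $(\Id-P_u)W$.
\end{proof}

This value of $\alpha$ is used in $\dm$ from now on. Since $\omega/2<\alpha<\omega$,
\begin{equation}\label{e.alpha}
\kappa\lesssim\kappa_0\ell^\alpha\lesssim(\kappa_0\kappa)^{1/2},\qquad\sup_t\int\kappa^2\dm+\int_{-T}^0\!\int\frac{\kappa^2}\tau\dm\dd t\lesssim\kappa_0^2.
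\end{equation}

\section{The Linearized Kinetic Equation}\label{s.linear}

\subsection{Norms and products}

For a list $\nu=(\nu_x,\nu_v)$ of derivatives, set $D^\nu=\ell^{|\nu_x|}c^{|\nu_v|}\partial_x^{\nu_x}\partial_v^{\nu_v}$. Derivatives are always taken in the variables $(x,v)$, and the result is then viewed as a function of $\xi$. In the tail norms we take $\theta=\lambda^{r-1}c$ and $\xi_0=u/c$. These are bounded by a constant $C_0$, and $\theta(\xi+\xi_0)=\lambda^{r-1}v$.

Fix $m\ge m_1+k+1$. For functions of $(x,v)$, we reuse the names of the velocity spaces:
\[
\norm g_{\sG}^2\coloneqq\sum_{|\nu|\le k}\int\norm{D^\nu g}_{\sG}^2\dm,\qquad\norm h_{\sE^m}^2\coloneqq\sum_{|\nu|\le k}\int\norm{D^\nu h}_{\sE^{m-|\nu|}}^2\dm,
\]
and likewise for $\sG_\pm$, $\sE^m_\pm$, and $*$. Powers of $\kappa$ and $\tau$ inside a norm are weights and are not differentiated. A subscript $\fB$ means that $\int\cdot\dm$ is replaced by the average over $\fB$. For each of these norms,
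\begin{equation}\label{e.local}
\norm\cdot^2\approx\sum_\fB\ell^{-2\alpha}\norm\cdot_\fB^2,\qquad\text{and so}\qquad\norm\cdot_\fB\lesssim\ell^\alpha\norm\cdot.
\end{equation}
For every $m$, the norms $\sE^m$ and $\sE^m_+$ are dominated by $\sG$ and $\sG_+$, respectively. The norm $*$ is dominated by all four.

\begin{lemma}\label{l.product}
For $\fq=\fq_1,\fq_3,\fq_4$,
\[
\norm{\fq(f_1,\dots)}_{\sE^m_-,\fB}\lesssim c^{d+\gamma}\sum_i\norm{f_i}_{\sE^m_+,\fB}\prod_{l\ne i}\norm{f_l}_{*,\fB}.
\]
Also, $\norm{\fq_2(f_1,f_2)}_{\sE^m_-,\fB}\lesssim c^{d+\gamma}\norm{f_1}_{*,\fB}\norm{f_2}_{\sE^{m+1}_+,\fB}$. For the terms of its Leibniz expansion in which $f_1$ is differentiated, $m+1$ may be replaced by $m$.
\end{lemma}

\begin{proof}
In each Leibniz term, call the factor outside the convolution \emph{principal}. For $\fq_4$, choose the one of the two with more derivatives. By \eqref{e.t2} and \eqref{e.t3}, the term is bounded by an $\sE_+$ norm of the principal factor times $*$ norms or weighted $L^\infty_\xi$ norms of the others. The $L^\infty_\xi$ norm is only needed for factors of order at most $k/2$. The extra weight in \eqref{e.t3} is supplied by the second local factor in $\fq_4$. In $\fq_2$, it is available whenever $f_2$ carries fewer than $|\nu|$ derivatives.

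The exponential weight does not depend on $x$, so the velocity norms at different points of $\fB$ are uniformly equivalent. We may therefore use Sobolev's inequality in $x$. If all nonprincipal factors have order at most $k/2$, we put them in $L^\infty_x$. Otherwise we keep the factor of highest order in $L^2_x$ and put the rest in $L^\infty_x$. This costs the principal factor $d$ powers of $\xx$, and more than $k/2>d+1$ are available.
\end{proof}

\subsection{The split system}

The estimate \eqref{e.t3} loses a weight, so we keep the corresponding nonlinear term in the linear operator, with a frozen coefficient $\phi$. Set
\[
\mathbf d\coloneqq\Lambda\tau^{-1}\xx^3,\qquad\mathbf a\coloneqq\kappa_0^{-1}c^{d+\gamma}\chi_*(\xi).
\]
The constant $\Lambda$ is fixed below, and $\chi_*$ is then chosen so that \eqref{e.t1} holds for the finitely many exponents that we use. We consider, for $W$, a microscopic function $g$, and a tail $h$,
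\begin{align}
\cT(\cM W+g)&=\bL g-\mathbf dg+\mathbf ah+S_1,\label{e.g}\\
\cT h&=\bL h-\kappa_0^{-1}\fq_2(\phi,h)-\mathbf ah+\mathbf dg+S_2.\label{e.h}
\end{align}
The artificial terms $\mathbf dg$ and $\mathbf ah$ cancel when the equations are added.

Fix $\psi^\flat\in C_c^\infty(\R^d;\R^{d+2})$ with $\int\psi^\flat\otimes\psi=\Id$. The initial data are
\begin{equation}\label{e.data}
W=W_c(x/\lambda),\qquad g=W\cdot\psi^\flat(\xi)-\cM W+g_0,\qquad h=0\qquad\text{at }t=-T,
\end{equation}
where $W_c\in Y_c$, and $g_0$ is microscopic with all derivatives and moments in $\sG$. Define $\tnorm{(W,g,h)}=\tnorm W+\tnorm g+\tnorm h$ by
\begin{align*}
\tnorm W&\coloneqq\sup_t\norm W_k+\norm{\tau^{-1/2}W}_{L^2_t,k},\\
\tnorm g&\coloneqq\sup_t\norm g_{\sG}+\norm{(\kappa\tau)^{-1/2}g}_{L^2_t\sG_+},\\
\tnorm h&\coloneqq\sup_t\norm{\kappa^{-1/2}h}_{\sE^m}+\norm{\kappa^{-1}\tau^{-1/2}h}_{L^2_t\sE^m_+}.
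\end{align*}

\begin{proposition}\label{p.linear}
Let $\Lambda$ be large and $\kappa_0$ small. Suppose that $\sup_{t,\fB}\norm\phi_{*,\fB}\le\kappa_0^{1/2}$, that $S_1$ is microscopic, and that
\[
\mathcal S\coloneqq\norm{g_0}_{\sG}+\norm{(\kappa\tau)^{1/2}S_1}_{L^2_t\sG_-}+\norm{\tau^{1/2}S_2}_{L^2_t\sE^m_-}<\infty.
\]
There is a unique $W_c\in Y_c$ for which the solution of \eqref{e.g}--\eqref{e.data} has finite norm on $[-T,0)$, and then $\tnorm{(W,g,h)}\lesssim\mathcal S$. The same holds with $m-1$ in place of $m$.
\end{proposition}

\begin{proof}
We first work on $[-T,t_1]$ with $t_1<0$, with constants independent of $t_1$. Lemma \ref{l.solvability} provides the solution and justifies the computations.

\medskip\noindent\textbf{Step 1: The tail.}
Differentiate \eqref{e.h} and compute the evolution of $\int\kappa^{-1}\norm{D^\nu h}_{\sE^{m-|\nu|}}^2\dm$. With respect to ${\rm d}x\dd v$, the weight is $e^{2\Lambda\brak{\lambda^{r-1}v}}$ times powers of $\ell$, $c$, and $\xx$. Transport of these powers contributes a factor at most $C\xx/\tau$. The commutator $[\partial_v,\cT]=\partial_x$ preserves $|\nu|$ and contributes $C/\tau$. Here $C$ is independent of $\Lambda$.

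For $|\xi|\ge2C_0$, we have $|\lambda^{r-1}v|\approx(\lambda/\ell)^{r-1}|\xi|$. Since $\dot\lambda=-\lambda^{1-r}$, $\ell\gtrsim\lambda$, and $r<2$,
\begin{equation}\label{e.key}
-\cT\brak{\lambda^{r-1}v}=\frac{r-1}{\lambda^r}\frac{|\lambda^{r-1}v|^2}{\brak{\lambda^{r-1}v}}\gtrsim\frac1\tau\min\Big\{\Big(\frac\ell\lambda\Big)^{2-r}|\xi|^2,\ \frac\ell\lambda|\xi|\Big\}\gtrsim\frac{\xx}\tau.
\end{equation}
For large $\Lambda$, this absorbs all transport terms on $|\xi|\ge2C_0$. On $|\xi|\le2C_0$ they are absorbed by the dissipation \eqref{e.t1}, which comes with the factor $(\kappa\tau)^{-1}$.

By \eqref{e.t2} and \eqref{e.t3}, the commutator of $D^\nu$ with $\bL-\mathbf a$ is bounded in $\sE_-^{m-|\nu|}$ by
\[
\frac C{\kappa\tau}\sum_{|\nu'|<|\nu|}\norm{D^{\nu'}h}_{\sE_+^{m-|\nu'|}}.
\]
It is absorbed when we sum the estimates with coefficients $N^{k-|\nu|}$, for $N$ large. By \eqref{e.t4} and the last statement of Lemma \ref{l.product}, the term containing $\phi$ is at most $C\kappa_0^{1/2}$ times the dissipation. Finally, $\norm{\tau^{1/2}\mathbf dg}_{\sE_-^m}\lesssim\norm{\tau^{-1/2}g}_{\sG_+}$. We conclude that
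\begin{equation}\label{e.step1}
\tnorm h\lesssim\mathcal S+\kappa_0^{1/2}\tnorm g.
\end{equation}

\medskip\noindent\textbf{Step 2: The Gaussian part.}
Since $\partial_tg$ and $\nabla_xg$ are microscopic, applying $\cP$ to \eqref{e.g} gives
\begin{equation}\label{e.W}
\cD W=-c\,\cP(\xi\cdot\nabla_xg)+\cP(\mathbf ah-\mathbf dg).
\end{equation}
In particular,
\begin{equation}\label{e.DW}
\norm{\tau^{1/2}\cD W}_{k-1}\lesssim\norm{\tau^{-1/2}g}_{\sG_+}+\norm{\kappa^{-1}\tau^{-1/2}h}_{\sE^m_+}\eqqcolon\mathcal R.
\end{equation}
We compute the evolution of
\[
(W,W)_k+\sum_{|\nu|\le k}N^{k-|\nu|}\int\norm{D^\nu g}_{\sG}^2\dm,
\]
using Lemma \ref{l.Euler} for the first term. In the second, transport of the weights and $[\partial_v,\cT]$ contribute at most $C\xx^3/\tau$, which $\mathbf d$ absorbs for large $\Lambda$. Each $D^\nu g$ is microscopic, so Lemma \ref{l.gauss}(ii) gives the dissipation $c_0\norm{(\kappa\tau)^{-1/2}g}_{\sG_+}^2$. The commutators with $\bL$ and $\mathbf d$ contain fewer derivatives of $g$. They are absorbed for large $N$, using Lemma \ref{l.gauss}(i).

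It remains to treat the coupling terms, which come from $\cT\cM W$ and $\mathbf ah$ in \eqref{e.g} and from the right side of \eqref{e.W}. Three of them contain $k+1$ derivatives. The first is the pairing of $\cM(\partial_t+u\cdot\nabla)\nabla^kW$ with $\nabla_x^kg$, which vanishes because $\nabla_x^kg$ is microscopic. The other two add up to
\[
-2\int\ell^{2k}c\,\Big[\partial_j\nabla^kW\cdot\cP(\xi_j\nabla_x^kg)+\nabla^kW\cdot\cP(\xi_j\partial_j\nabla_x^kg)\Big]\dm,
\]
and an integration by parts removes the extra derivative. In all other terms, $\partial_tW$ carries at most $k-1$ derivatives and is controlled through \eqref{e.DW}. The coupling terms are therefore bounded by $C\mathcal R\big(\mathcal R+\norm{\tau^{-1/2}W}_k\big)$.

By \eqref{e.step1}, $\norm{\mathcal R}_{L^2_t}\lesssim\mathcal S+\kappa_0^{1/2}\tnorm g$. Integrating in time, we obtain, for small $\kappa_0$,
\begin{equation}\label{e.step2}
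\tnorm{(W,g,h)}\lesssim\mathcal S+\norm{W(-T)}_k+\norm{\tau^{-1/2}W}_{L^2_t,0}.
\end{equation}

\medskip\noindent\textbf{Step 3: The low modes.}
Let $W_1=\chi(2x)W$. It is supported in the self-similar region, and it equals $W$ at $t=-T$ when $T$ is small. Since $\ell\approx1$ outside $B_1$, the terms created by the cutoff are $O(T^{1/2}\tnorm W)$ in $L^2_t$. Using ${\rm d}t=\lambda^r{\rm d}s$, $\alpha<\alpha'<\alpha+r/2$, and \eqref{e.DW}, we find
\begin{gather*}
\norm{\tau^{-1/2}W}_{L^2_t,0}\lesssim\norm{e^{\alpha s}W_1}_{L^2_sY}+T^{1/2}\tnorm W,\qquad e^{\alpha s}\norm{W_1}_Y\lesssim\tnorm W,\\
\norm{e^{\alpha s}(\partial_s-\cL)W_1}_{L^2_sY}\lesssim\norm{\tau^{1/2}\cD W_1}_{L^2_t,k-1}\lesssim\mathcal S+\kappa_0^{1/2}\tnorm{(W,g,h)}.
\end{gather*}
Also, $\norm{W(-T)}_k\lesssim e^{\alpha s_0}\norm{W_c}_Y$ with $s_0=s(-T)$, since $Y_c$ is finite dimensional. Lemma \ref{l.dichotomy} and \eqref{e.step2} now show that
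\begin{equation}\label{e.apriori}
P_uW_1(t_1)=0\quad\Longrightarrow\quad\tnorm{(W,g,h)}\lesssim\mathcal S\quad\text{on }[-T,t_1].
\end{equation}

The map $W_c\mapsto P_uW_1(t_1)$ is affine, between spaces of the same finite dimension. Its linear part is injective by \eqref{e.apriori} with $\mathcal S=0$, so the map has a zero. These zeros remain bounded as $t_1\to0$, and any limit point gives the desired solution. For uniqueness, apply the same estimates to the difference of two solutions, using the case $s_1=\infty$ of Lemma \ref{l.dichotomy}.
\end{proof}

\section{Construction of the Singular Solution}\label{s.construction}

We now prove Theorem \ref{t.lift}.

\subsection*{Step 1: The Approximate Solution}

Using $\nabla\mu=-2\beta\xi\tilde\mu$ and \eqref{e.Euler}, we compute
\[
\cT M=2\beta\tilde\mu(\xi)\Big[\Big(\xi\otimes\xi-\frac{|\xi|^2}d\Id\Big):\nabla u+(|\xi|^2-d)\,\xi\cdot\nabla c\Big]+R_\chi.
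\]
The remainder $R_\chi$ comes from the cutoff. It is supported outside $B_2$, and it is bounded in $\cG$ together with its derivatives. The first term is microscopic by \eqref{e.mu}. By Lemma \ref{l.gauss}(iii) and \eqref{e.symbols}, it equals $\bL F_1$ for a microscopic function $F_1$ satisfying, at each $(t,x)$ and for all $j,\nu$,
\[
\norm{\xx^jD^\nu F_1}_{\sG}+\tau\norm{\xx^jD^\nu\cT F_1}_{\sG}\lesssim\kappa.
\]
This is the Chapman--Enskog correction. By \eqref{e.alpha} and $T=\kappa_0^2$,
\begin{equation}\label{e.residual}
\norm{F_1(-T)}_{\sG}+\norm{\tau^{1/2}(\cT F_1+R_\chi)}_{L^2_t\sE^m_-}\lesssim\kappa_0.
\end{equation}

\subsection*{Step 2: The Fixed Point}

We look for $f=M+\phi$ with $\phi=F_1+\cM W+g+h$. The nonlinear term
\[
\mathbf N(\phi)\coloneqq\kappa_0^{-1}Q(M+\phi)-\bL\phi
\]
expands into monomials in $M$, $F_1$, $\cM W$, $g$, and $h$, each with at least two factors other than $M$. Set
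\[
S_1\coloneqq\mathbf N(\cM W)+\mathbf N'(\cM W)F_1,\qquad S_2\coloneqq\mathbf N(\phi)-S_1+\kappa_0^{-1}\fq_2(\phi,h)-\cT F_1-R_\chi.
\]
Then $S_1$ is microscopic. It consists of the monomials that contain neither $g$ nor $h$ and contain $F_1$ at most once. With these sources, \eqref{e.g} and \eqref{e.h} imply \eqref{e.scaled}.

For $z=(W,g,h)$ with $\tnorm z\le C_1\kappa_0$, let $\Gamma(z)$ be the solution given by Proposition \ref{p.linear}, with $\phi$, $S_1$, $S_2$ computed from $z$ and with $g_0=-F_1(-T)$. By \eqref{e.local} and \eqref{e.alpha},
\begin{equation}\label{e.small}
\norm{F_1}_{\sG_+,\fB}+\norm{\cM W}_{\sG_+,\fB}+\norm g_{*,\fB}+\norm h_{*,\fB}\lesssim C_1\kappa_0\ell^\alpha\lesssim C_1(\kappa_0\kappa)^{1/2}.
\end{equation}
So $\phi$ satisfies the hypothesis of the proposition. Each monomial carries the factor $(\kappa\tau)^{-1}$. We estimate them on each ball $\fB$, and then sum using \eqref{e.local}.
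\begin{itemize}
\item A monomial in $S_1$ contains $\cM W$ and another factor bounded by \eqref{e.small}. By Lemma \ref{l.gauss}(i) and the algebra property of $H^k(\fB)$, it contributes at most $CC_1\kappa_0^{1/2}\norm{\tau^{-1/2}W}_{L^2_t,k}$ to $\mathcal S$.
\item Consider a monomial in $S_2$ that contains $g$ or $h$. We use Lemma \ref{l.product}, placing one such factor in its dissipation norm and bounding the other factors by \eqref{e.small}, or by a constant in the case of $M$. No weight is lost, because $\fq_2(\phi,h)$ has been removed. The contribution is at most $CC_1\kappa_0^{1/2}(\tnorm g+\tnorm h)$.
\item The remaining monomials contain $F_1$ at least twice. By \eqref{e.alpha}, they contribute at most $C\kappa_0(1+\tnorm W)$.
\end{itemize}
Together with \eqref{e.residual}, this gives $\tnorm{\Gamma(z)}\le C\kappa_0+CC_1^2\kappa_0^{3/2}$. Hence $\Gamma$ preserves the ball if $C_1$ is large and $\kappa_0$ is small.

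Let $\tnorm\cdot'$ denote the norm with $m-1$ in place of $m$. By multilinearity, the same estimates bound the differences of the sources for $z$ and $z'$ by $C\kappa_0^{1/2}\tnorm{z-z'}'$. The equation for $\Gamma(z)-\Gamma(z')$ has one more source, $-\kappa_0^{-1}\fq_2(\phi-\phi',h'')$, where $h''$ is the tail of $\Gamma(z')$. By Lemma \ref{l.product}, it contributes at most $C\tnorm{z-z'}'\,\tnorm{h''}\lesssim\kappa_0\tnorm{z-z'}'$. So $\Gamma$ is a contraction for $\tnorm\cdot'$. The ball is complete for this norm by weak lower semicontinuity, and $\Gamma$ has a fixed point.

We have constructed a solution $f$ of \eqref{e.scaled}. On compact subintervals of $[-T,0)$, it is bounded in $H^k_{x,v}$ with an exponential weight in $v$. By Sobolev's inequality and the equation, it has the regularity and decay in Definition \ref{d.classical}. By \eqref{e.small},
\begin{equation}\label{e.pointwise}
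|f-\mu(\xi)|\lesssim\kappa_0\ell^\alpha\xx^{-m_0}.
\end{equation}
Hence $\rho\approx c^d$ and $\mathcal E\approx c^{d+2}$, which is \eqref{e.rates}. The upper bound on $f$ follows as well. Since $u(t,0)=0$, $c(t,0)\to\infty$, and $\ell(t,0)\to0$, we also get $f(t,0,v)\to\mu(0)=1/(1+\eps)$.

\subsection*{Step 3: Positivity and Pauli Exclusion}

By \eqref{e.data}, the initial datum is
\[
f(-T)=\mu(\xi)+W(-T)\cdot\psi^\flat(\xi).
\]
Here $W(-T)$ is smooth and $O(\kappa_0)$, and $\psi^\flat$ has compact support. So $f(-T)$ is a Schwartz function with $f(-T)>0$ and $\eps f(-T)<1$.

The Pauli bound at later times follows from \eqref{e.pointwise}. By Lemma \ref{l.coeff} and \eqref{e.small}, $A[\tilde f]\ge\frac12A[\tilde M]\ge0$. We view \eqref{e.scaled} as a linear equation in divergence form with drift $b[f](1-\eps f)$. Kato's inequality shows that $\iint\max(-f,0)$ is nonincreasing, so $f\ge0$.

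\subsection*{Step 4: Uniqueness}

Let $f'$ be another classical solution with the same datum, and put $\varphi=f'-f$. We work on a compact time interval. With $B=b[f](1-\eps f-\eps f')$,
\[
\kappa_0\cT\varphi=\nabla_v\cdot\big(A[\tilde f]\nabla_v\varphi-B\varphi\big)+\nabla_v\cdot\big(A[\tilde f'-\tilde f]\nabla_vf'-b[\varphi]\tilde f'\big).
\]
Let $w=\brak v^{|\gamma|+2}$. The last term is bounded in $L^1(w)$ by $C\norm\varphi_{L^1(w)}$, because the kernels are locally integrable and $f'$ decays rapidly with two derivatives. Next,
\[
\operatorname{tr}A[\tilde f]+b[\tilde f]\cdot v=-(d-1)\int|v-v_*|^\gamma(v-v_*)\cdot v_*\,\tilde f_*\dd v_*=O(\brak v^{\gamma+1}),
\]
and $A[\tilde f]v\cdot v=O(\brak v^{\gamma+2})$. For large $|v|$, we also have $B\cdot v\le-c_0\brak v^{\gamma+2}$. Therefore,
\[
\nabla_v\cdot(A[\tilde f]\nabla_vw)+B\cdot\nabla_vw\le\big(C+C\brak v^{\gamma-1}-c_0\brak v^\gamma\big)w\le Cw.
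\]
Kato's inequality gives $\frac{\rm d}{{\rm d}t}\iint|\varphi|w\le C\iint|\varphi|w$, so $\varphi=0$. Undoing the scaling in \eqref{e.scaled} and translating time completes the proof of Theorem \ref{t.lift}, and hence of Theorem \ref{t.main}. \qed

\appendix

\section{Solvability of the Linearized System}\label{s.appendix}

\begin{lemma}\label{l.solvability}
Under the hypotheses of Proposition \ref{p.linear}, for every $W_c\in Y_c$ and $t_1<0$, the system \eqref{e.g}--\eqref{e.data} has a unique solution of finite norm on $[-T,t_1]$. It satisfies \eqref{e.step1} and \eqref{e.step2}.
\end{lemma}

\begin{proof}
In this proof, constants may depend on $t_1$ and $\kappa_0$. We use the unknowns $g_1=\cM W+g$ and $h$. Then $\bL g=\bL g_1$, and $\mathbf dg$ differs from $\mathbf dg_1$ by a term that is bounded on $\sG$. By Lemma \ref{l.gauss},
\begin{equation}\label{e.Garding}
\brak{Lg_1,g_1}_{\sG}\le-c_0\norm{g_1}_{\sG_+}^2+C\norm{g_1}_{\sG}^2.
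\end{equation}

Suppose first that $\phi$, $S_1$, and $S_2$ are smooth and compactly supported in $v$. Add the operator $-\eta(\Delta_{x,v}^2+\brak v^{N'})$ to the right side of both equations. For $N'$ large, all other terms, and all commutators with our weights, are of lower order relative to this operator. The regularized system is thus parabolic, and has a smooth solution in the weighted spaces. The new term contributes at most $C\eta$ times the energy to each energy estimate.

We estimate $h$ as in Step 1 of Proposition \ref{p.linear}. We estimate $g_1$ as we estimated $g$ in Step 2, using \eqref{e.Garding} in place of coercivity; no term with an extra derivative appears. Derivatives of the smooth function $\phi$ are treated like derivatives of $M$. We may assume that $\Lambda$, $\chi_*$, and $\kappa_0$ were chosen so that these estimates also apply with $(k+1,m+|\gamma|+3)$ in place of $(k,m)$. Gr\"onwall's inequality gives bounds independent of $\eta$. Letting $\eta\to0$, we obtain a solution with enough regularity and decay to justify Steps 1 and 2.

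In general, we approximate $\phi$, $S_1$, and $S_2$ by truncation in $v$ followed by mollification. We subtract $\cP S_1\cdot\psi^\flat$ from the approximation of $S_1$ to keep it microscopic. By \eqref{e.step2} and Gr\"onwall's inequality, the approximate solutions are bounded in $\tnorm\cdot$. A subsequence converges weakly to a solution, and $W$ converges strongly in $L^2_{t,x}$ by \eqref{e.W}. Both estimates pass to the limit. Uniqueness follows from the same energy estimates with no derivatives and the tail norm $\sE^{m_1}$, which are justified for every solution of finite norm once $m$ is large.
\end{proof}

\end{document}
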